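\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\PS}{\mathbb{P}_{\mathbf{\Sigma}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\dn}{{\downarrow}}
\newcommand{\up}{{\uparrow}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}
\title[Non-full strong exceptional collections of line bundles]
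{Strong exceptional collections of line bundles of maximal length on Fano toric
Deligne-Mumford stacks need not be full}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct Fano toric Deligne-Mumford stacks $\PS$ with a strong exceptional
collection of line bundles whose length is the rank of $K_0(\PS)$ and which does
not generate the derived category. This disproves a conjecture of Borisov and
Wang. Such collections also exist on the permutohedral varieties of all
sufficiently large dimensions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A nonzero admissible subcategory of a derived category is called a phantom if its
Grothendieck group and its Hochschild homology vanish. The first phantoms were
found on Barlow surfaces \cite{BGKS} and on products of surfaces of general type
\cite{GO}. Krah \cite{Kr} then found one on the blow-up of $\mathbb P^2$ in ten
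general points. It is the orthogonal of an exceptional collection of line bundles
of \emph{maximal length}, that is, of length equal to the rank of $K_0$. This
collection is not strong. Kalck observed that suitable shifts of its members have
no extensions of positive degree (see the introduction of \cite{Kr}), and Chang
and Tang \cite{CT} used this to construct a pretilting module of full rank which
is not tilting.

\smallskip

Toric stacks with projective coarse space have full exceptional collections by
Kawamata \cite{Ka}. Full collections of line bundles need not exist, even on toric
Fano varieties \cite{E}. Full strong ones do exist on Fano toric DM stacks of
Picard rank or dimension at most two \cite{BH}, and on permutohedral varieties
\cite{S}. Borisov and Wang proposed that on a Fano toric stack, the fullness of a
strong collection of line bundles can be read off from its length.

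\begin{conjecture}[{\cite[Conjecture 1.1]{BW}}]\label{conj}
If $\PS$ is a Fano toric DM stack, then a strong exceptional collection of
$\operatorname{rk}K_0(\PS)$ line bundles generates $\mathbf D^b(coh(\PS))$.
\end{conjecture}

They proved this for Picard rank at most two. For smooth projective toric
varieties of Picard rank two, Altmann and Witt \cite{AW} removed the hypotheses
``Fano'' and ``strong''. Exceptional collections of line bundles of maximal length
are also full on $(\mathbb P^1)^3$, see \cite{AA}.

\smallskip

In this paper we show that Conjecture \ref{conj} is false. Let
$[n]=\{1,\dots,n\}$ and $N=\Z^n/\Z(1,\dots,1)$. The \emph{permutohedral fan} has a
ray through $e_S=\sum_{i\in S}e_i$ for every nonempty proper subset $S$ of $[n]$.
Its cones correspond to the chains of such subsets.

\begin{theorem}\label{main}
Let $n$ be sufficiently large. Let $\mathbf\Sigma$ be the permutohedral fan with
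the lattice points $v_S=n_Se_S$, where either
$$\mathrm{(a)}\quad n_S=\frac{3\cdot n!}{|S|\,(n-|S|)}\ \text{ for all }S,
\qquad\text{or}\qquad \mathrm{(b)}\quad n_S=1\ \text{ for all }S.$$
In case $\mathrm{(a)}$, $\PS$ is a Fano toric DM stack, and in case $\mathrm{(b)}$
it is a smooth projective toric variety. In both cases $\PS$ has a strong
exceptional collection of line bundles of maximal length which is not full. The
orthogonal of this collection is a phantom.
\end{theorem}

The main idea is that the order ideals of a finite poset behave like equivariant
line bundles. Take any category over $\Q$ with a full exceptional collection, and
any exceptional sequence in it. We show that the orthogonal of this sequence is
also the orthogonal of a \emph{strong} collection of order ideals. We apply this
to Krah's example and arrange that the poset consists of the faces of a simplex.
These faces are among the polytopes of Sanchez's collection \cite{S} on the
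permutohedral variety. We extend that collection to root stacks, and then exchange
the faces of the simplex for our ideals.

\smallskip

Section \ref{prelim} recalls what we need about toric stacks and posets. In
Section \ref{strong} we turn exceptional sequences of ideals into strong ones. In
Section \ref{phantoms} we construct phantoms on posets, and in Section
\ref{simplex} we move them to the boundary of a simplex. Theorem \ref{main} is
proved in Section \ref{toric}. Section \ref{comments} lists some questions that we
do not settle.

\section{Line bundles on toric stacks and ideals in posets}\label{prelim}

In an exceptional sequence or a semiorthogonal decomposition, $\RHom$ vanishes
from later to earlier terms. An exceptional sequence $T$ in a category
$\mathcal D$ generates an admissible subcategory $\langle T\rangle$, and
$\mathcal D/\langle T\rangle$ is equivalent to
${}^\perp T=\{F\mid \RHom(F,T)=0\}$. The empty space has one-dimensional reduced
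cohomology, in degree $-1$.

\smallskip

Let $\mathbf\Sigma=(\Sigma,\{v_S\}_{S\in\cS})$ be a complete simplicial stacky fan
in a lattice $N$. The stack $\PS$ of \cite{BCS} is the quotient of an open set
$\mathcal U\subset\C^{\cS}$ by a subgroup of $\T=(\C^*)^{\cS}$. It is \emph{Fano}
if the $v_S$ are the vertices of a convex polytope with face fan $\Sigma$. By an
equivariant sheaf we mean a $\T$-equivariant sheaf on $\mathcal U$. For
$h\in\Z^{\cS}$, let $\cL(h)$ be the equivariant line bundle generated by the
Laurent monomial with exponent $h$. We embed $M=N^*$ in $\Z^{\cS}$ by
$m\mapsto(m\cdot v_S)_S$. A subset of $\cS$ is identified with the subcomplex of
$\Sigma$ that it spans. The following facts are standard, see \cite{BCS,BHo,BH}.

\begin{proposition}\label{standard}
We have $\mathrm{Pic}(\PS)=\Z^{\cS}/M$. The rank of $K_0(\PS)$ is the sum of
$|\det(v_S)_{S\in\sigma}|$ over the maximal cones $\sigma$. For equivariant
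complexes $F,F'$ we have
$\Ext^i(F,F')=\bigoplus_{m\in M}\Ext^i_\T(F,F'\otimes\cL(m))$, and
$$\Ext^i_\T(\cL(h'),\cL(h))=\widetilde H^{i-1}(\{S\mid h(S)>h'(S)\};\C).$$
A finite set of line bundles with no $\Ext^{>0}$ between its members can be
ordered to form a strong exceptional collection.
\end{proposition}

All our posets are finite. A poset is \emph{pointed} if it has a least element
$0$, and an \emph{atom} is an element covering $0$. A \emph{module} on $P$ is a
contravariant functor from $P$ to finite-dimensional $\Q$-vector spaces, and
$D(P)$ is the bounded derived category of modules. We identify an order-convex
subset of $P$ with the module which is $\Q$ on it, with identity maps, and zero
elsewhere. The indecomposable projectives are $\dn p=\{q\le p\}$ and the
indecomposable injectives are $\up p=\{q\ge p\}$. We have
$$\RHom(\dn p,F)=F(p),\qquad \RHom(F,\up p)=F(p)^*.$$

An \emph{ideal} is a nonempty lower set. If $P$ is an ideal of $P'$, then extension
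by zero is fully faithful and left adjoint to restriction, and
\begin{equation}\label{extend}
D(P')=\langle D(P),\ \dn r\ (r\in P'\setminus P)\rangle .
\end{equation}
Topological notions for posets refer to order complexes. We often use that a
monotone self-map which is $\le\mathrm{id}$ is homotopic to the identity.

\begin{lemma}\label{ext}
Let $P$ be a pointed poset and let $U,U'$ be ideals.
\begin{enumerate}
\item $\Ext^i(U,U')=\widetilde H^{i-1}(U\setminus U';\Q)$. In particular $U$ is
exceptional, and $\Hom(U,U')\ne0$ if and only if $U\subseteq U'$.
\item For $p\ne0$ put $\ell_p=P\setminus\up p$. Then $\Ext^{>0}(U,\ell_p)=0$, and
$\ell_p\subseteq\ell_q$ if and only if $p\le q$. Moreover $\RHom(F,\ell_p)=0$ if
and only if $F(p)\to F(0)$ is a quasi-isomorphism.
\end{enumerate}
\end{lemma}
\begin{proof}
$(1)$ By adjunction we may assume $P=U$. Extension by zero from an upper set $Z$
is exact and right adjoint to restriction, so $\Ext^i(P,Z)=H^i(Z)$. Now use
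$0\to U'\to P\to P\setminus U'\to0$ and the contractibility of $P$.

$(2)$ The set $U\setminus\ell_p=U\cap\up p$ is empty or has a least element. The
last claim follows from $0\to\ell_p\to\up0\to\up p\to0$.
\end{proof}

\begin{definition}
A \emph{strong family} is a set of ideals of a pointed poset with no $\Ext^{>0}$
between its members. A triangulated category is \emph{realizable} on $P$ if it is
equivalent to $D(P)/\langle T\rangle$ for a strong family $T$. It is realizable if
it is realizable on some pointed poset.
\end{definition}

We always order a strong family compatibly with inclusion. It is then a strong
exceptional collection. The next lemma is a special case of silting reduction
\cite{IY}.

\begin{lemma}\label{reduction}
Let $R$ be a strong family in $P$, and let $U_1,\dots,U_k$ be ideals such that
every $R\cup\{U_j\}$ is strong. If there is no $\Ext^{>0}$ between the images of
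the $U_j$ in $D(P)/\langle R\rangle$, then $R\cup\{U_1,\dots,U_k\}$ is strong.
\end{lemma}
\begin{proof}
A morphism $U_i\to U_j[l]$ with $l>0$ vanishes in the quotient. Hence it factors
through a bounded complex $C$ of direct sums of members of $R$. Consider the
brutal truncations $C^{\ge0}\to C\to C^{<0}$. Since $\Hom(U_i,C^{<0})=0$, the
morphism factors through $C^{\ge0}$. But $\Hom(C^{\ge0},U_j[l])=0$.
\end{proof}

\section{From exceptional sequences to strong families}\label{strong}

On the poset $\{0<1\}$ consider the modules $x_0=\{0\}$, $x_1=\{0,1\}$,
$x_2=\{1\}$, and put $x_{t+3}=x_t[1]$ for $t\in\Z$. There are exact triangles
$x_{t-1}\to x_t\to x_{t+1}$ of nonzero maps. The derived Nakayama functor $\nu$
sends $\dn p$ to $\up p$. It satisfies $\nu x_t=x_{t+1}$ and, as is well known,
$\nu^3\cong[1]$.

Let $V$ be a nonempty finite set, and let $2^V=\{0<1\}^V$ be the poset of its
subsets. For $t\in\Z^V$ let $\nu^t$ be the autoequivalence of $D(2^V)$ which
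applies $\nu^{t_v}$ in the factor $v$. We write $\nu_B$ when $t$ is the indicator
function of $B\subseteq V$, and we put $\mathbf 1=(1,\dots,1)$. Then
$\nu^{3\cdot\mathbf 1}\cong[\,|V|\,]$. A \emph{box} is an object
$$x_t=\boxtimes_{v\in V}\,x_{t_v}=\nu^t(\dn\emptyset).$$
Every interval of $2^V$ is a box.

\medskip

{\bf Main idea.} If $(E_1,\dots,E_k)$ is an exceptional sequence and the integers
$d_j$ increase fast enough, then there is no $\Ext^{>0}$ between the objects
$E_j[d_j]$. The shift of an ideal is not an ideal, but it can be one modulo a
strong family $R$ in a larger poset, and then Lemma \ref{reduction} applies. We
obtain such shifts by embedding everything in a cube, where a power of $\nu$ is a
shift.

\begin{lemma}\label{cube}
Let $P\ne\{0\}$ be a pointed poset and $V=P\setminus\{0\}$. There is a fully
faithful functor $\iota\colon D(P)\to D(2^V)$ which sends ideals to ideals and
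simple modules at atoms to boxes. There is an exceptional sequence of boxes
$F_1,\dots,F_k$ with $D(2^V)=\langle F_1,\dots,F_k,\iota D(P)\rangle$.
\end{lemma}
\begin{proof}
Put $(\iota F)(a)=F(\max a)$ if $a$ is a chain of $P$, where $\max\emptyset=0$, and
$(\iota F)(a)=0$ otherwise. This exact functor acts on ideals and on simple modules
at atoms as stated. The map $a\mapsto a\setminus U'$ retracts
$\iota U\setminus\iota U'$ onto the poset of nonempty chains of $U\setminus U'$. By
Lemma \ref{ext}, $\iota$ preserves $\RHom$ between projectives, so it is fully
faithful.

For a chain $c\subseteq V$ with $|c|\ge2$, put $c^-=c\setminus\{\min c\}$ and
$$F_c=\ker(\up c^-\to\up c)=\{a\mid c^-\subseteq a,\ \min c\notin a\}.$$
Then $\RHom(G,F_c)=0$ if and only if $G(c)\to G(c^-)$ is a quasi-isomorphism. So
$\RHom(F_d,F_c)\ne0$ only if exactly one of $c,c^-$ lies in $F_d$. If this is $c$,
then $\min c\in d^-$, so $\min d<\min c$. If it is $c^-$, then $\min d=\min c$ and
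$d\subseteq c$. Order the $F_c$ first by $\min c$, using a linear extension of $P$,
and then by $|c|$. After them put the injectives $\up a$, for $a$ not a chain, by
increasing $|a|$. These injectives vanish on chains, so we get an exceptional
sequence of boxes.

Its left orthogonal consists of the complexes whose cohomology modules $G$ vanish
on non-chains and invert all maps $G(c)\to G(c^-)$. Such a module inverts the maps
$G(c)\to G(\{\max c\})$. It is therefore $\iota F$, where $F(0)=G(\emptyset)$,
$F(p)=G(\{p\})$, and for $0<p<q$ the structure map is
$G(\{q\})\cong G(\{p,q\})\to G(\{p\})$. Chains with three elements show that these
maps compose. Hence the left orthogonal is $\iota D(P)$.
\end{proof}

\begin{lemma}\label{rotate}
If $(E_1,\dots,E_k)$ is an exceptional sequence of ideals and boxes in $D(2^V)$,
then $D(2^V)/\langle E_1,\dots,E_k\rangle$ is realizable.
\end{lemma}
\begin{proof}
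Let $P$ be a pointed poset which contains $2^V$ as an ideal. Put
$R=\{\dn r\mid r\notin 2^V\}$, and let
$\pi\colon D(P)\to D(P)/\langle R\rangle=D(2^V)$ be the quotient functor, see
\eqref{extend}. A monotone map $f\colon P\to2^V$ with $f(0)=\emptyset$ is called a
\emph{stage at time} $t\in\Z^V$ if
$$f^*D(2^V)\subseteq{}^\perp R\qquad\text{and}\qquad \pi f^*\cong\nu^t.$$
Then $f^*$ is fully faithful. The identity of $2^V$ is a stage at time $0$.

\smallskip

{\bf Step 1.} Given a stage and $\emptyset\ne B\subseteq V$, we increase the
coordinates $t_v$, $v\in B$, by one. For $a\subseteq V$ put
$$\lambda_a=\{b\subseteq V\mid b\setminus B\subseteq a,\ b\not\supseteq a\cap B\}.$$
This set is empty if $a\cap B=\emptyset$. Otherwise it is the ideal
$\ell_{a\cap B}\times\dn(a\setminus B)$ of $2^B\times2^{V\setminus B}$. By Lemma
\ref{ext} and the K\"unneth formula these ideals form a strong family, with
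$\lambda_a\subseteq\lambda_c$ if and only if $a\subseteq c$. Note that
$\nu_B(\dn a)=\dn(a\cup B)\setminus\lambda_a$.

Form $P'$ by adding to $P$ an element $r_a$ for each $a$ that meets $B$. Declare
$r_a\le r_c$ if $a\subseteq c$, and $p<r_a$ if $f(p)\in\lambda_a$. Put
$f'(p)=f(p)\setminus B$ and $f'(r_a)=a$. Let $\kappa_a=\dn r_a$ if $a$ meets $B$,
and $\kappa_a=0$ otherwise. We have exact sequences, natural in $a$,
\begin{gather}
0\to\kappa_a\to f'^*(\dn a)\to f^*\nu_B(\dn a)\to0,\label{seq1}\\
0\to f^*\lambda_a\to f^*(\dn(a\cup B))\oplus\kappa_a\to f'^*(\dn a)\to0.\label{seq2}
\end{gather}
By \eqref{seq1}, $\pi f'^*\cong\nu^t\nu_B$ and $\RHom(f'^*(\dn a),R)=0$. Now apply
$\RHom(-,\dn r_c)$ to \eqref{seq2}. We have
$\RHom(f^*F,\dn r_c)=\RHom(F,\lambda_c)$. This vanishes for $F=\dn(a\cup B)$,
because $a\cup B\notin\lambda_c$. The map
$\RHom(\kappa_a,\dn r_c)\to\RHom(\lambda_a,\lambda_c)$ is an isomorphism. Hence
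$\RHom(f'^*(\dn a),\dn r_c)=0$, and $f'$ is a stage.

\smallskip

{\bf Step 2.} Write $E_j=\nu^{t_j}(U_j)$ with $U_j$ an ideal. Adding a multiple of
$3\cdot\mathbf 1$ to $t_j$ only shifts $E_j$. So we may assume that $t_1\ge0$, that
$t_{j+1}\ge t_j+\mathbf 1$, and that there is no $\Ext^{>0}$ between the $E_j$.
Using Step 1, pass through the times $t_1,\dots,t_k$, and leave each $t_j$ with
$j<k$ by a step with $B=V$. At time $t_j$ record the ideal $X_j=f^{-1}(U_j)$. It
remains an ideal of all later posets, and $\pi X_j=E_j$.

Let $R$ be the family of the last poset. Its members are projective. By Lemma
\ref{reduction}, the family $R\cup\{X_1,\dots,X_k\}$ is strong once we know that
$\Ext^{>0}(X_j,\dn r)=0$ for all $\dn r\in R$. If $r$ is present at time $t_j$,
this is part of the definition of a stage. If $r=r_a$ is added in the next step,
the group is $\Ext^{>0}(U_j,\ell_a)=0$. After that step all our maps send $X_j$ to
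$\emptyset$, so $X_j\subseteq\dn r$ for every later $r$.
\end{proof}

\begin{corollary}\label{makestrong}
Let $P$ be a pointed poset. If $T$ is an exceptional sequence of ideals and simple
modules at atoms, then $D(P)/\langle T\rangle$ is realizable.
\end{corollary}
\begin{proof}
This is clear for $P=\{0\}$. Otherwise apply Lemma \ref{rotate} to the sequence
$(F_1,\dots,F_k,\iota T)$ of Lemma \ref{cube}.
\end{proof}

\section{Phantoms on posets}\label{phantoms}

In this section we pass from ideals to arbitrary exceptional objects.

\medskip

{\bf Main idea.} Given an exceptional object $G$, we enlarge the category by an
object $J$ with $\RHom(J,-)=\RHom(G,-)$ on the old category. We do it so that $J$
is a Koszul complex of ideals and the fiber of $J\to G$ is the simple module at an
atom. Dividing by these two objects has the same effect as dividing the old
category by $G$.

\begin{lemma}\label{spaces}
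Let $P$ be any poset and $G\in D(P)$. There are a nonempty finite simplicial
complex $K$ and nonempty subcomplexes $K_p$, increasing in $p\in P$, such that the
complex of modules $p\mapsto\widetilde C^*(K_p;\Q)$ is isomorphic in $D(P)$ to a
shift of $G$.
\end{lemma}
\begin{proof}
Dually, we show that every bounded complex $F$ of covariant functors has the form
$p\mapsto\widetilde C_*(K_p;\Q)$ up to shift. For $F=0$ take a point. Every complex
is obtained from $0$ by taking successive cones of maps $\Q_p[j]\to F$, where
$\Q_p$ is the projective covariant functor at $p$. If $F$ is given by $(K_p)$, such
a map is a class in $\widetilde H_j(K_p;\Q)$. Suspending all complexes only shifts
$F$. Rational stable homotopy equals rational reduced homology \cite{Se}. So after
enough suspensions, a nonzero multiple of the class is represented by a simplicial
map from a triangulated sphere to $K_p$. Attach its simplicial mapping cone to $K$
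and to all $K_q$ with $q\ge p$. The new family gives the required cone.
\end{proof}

Now let $P$ be pointed, $P_+=P\setminus\{0\}$, and let $G\in D(P)$ satisfy
$G(0)=0$. Apply Lemma \ref{spaces} to $G|_{P_+}$. Let $A$ be the vertex set of $K$,
and regard the $K_p$ as ideals of $2^A$. Define a pointed poset
$$W=\{0\}\sqcup2^A\sqcup P_+$$
by keeping the orders of $2^A$ and $P_+$ and declaring $c<p$ if $c\in K_p$. Let
$g\colon W\to P$ be the map which collapses $2^A$ to $0$. Let $S$ be the simple
module at the atom $\emptyset\in2^A$. For $c\in2^A$ we take $\up c$ and $\ell_c$
in $W$. Let $J$ be the Koszul complex
$$\up\emptyset\to\bigoplus_{|c|=1}\up c\to\dots\to\up A,$$
starting in degree $0$. The Koszul complex with every $\up c$ replaced by $W$ is
exact, so $J$ is isomorphic to a shift of
\begin{equation}\label{koszul}
\ell_\emptyset\to\bigoplus_{|c|=1}\ell_c\to\dots\to\ell_A .
\end{equation}

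\begin{lemma}\label{adjoin}
The functor $g^*$ is fully faithful, $J$ is exceptional, and
$$D(W)=\langle\ \ell_c\ (\emptyset\ne c\subseteq A),\ J,\ g^*D(P)\ \rangle .$$
After a shift of $G$ there is an exact triangle $S\to J\to g^*G$. The module $S$ is
left orthogonal to $g^*D(P)$ and to $\ell_c$ for $c\neq\emptyset$. In particular
$\RHom(J,g^*F)\cong\RHom(G,F)$ for $F\in D(P)$.
\end{lemma}
\begin{proof}
For ideals $U,U'$ we have $g^{-1}U\setminus g^{-1}U'=U\setminus U'$, so $g^*$ is
fully faithful. By Lemma \ref{ext}, its image is the left orthogonal of the strong
family $\{\ell_c\mid c\subseteq A\}$. The values of $J$ are
$$J(0)=0,\qquad J(\emptyset)=\Q,\qquad J(c)\simeq0\ \ (c\ne\emptyset),\qquad
J(p)=\widetilde C^{*-1}(K_p;\Q).$$
This gives the triangle. It also shows that $J$, like $S$, is left orthogonal to
$\ell_c$ and to $\up c$ for $c\ne\emptyset$. So
$\RHom(J,J)=\RHom(J,\up\emptyset)=\Q$, and \eqref{koszul} gives the decomposition.
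Finally $S$ is the cokernel of $\dn0\to\dn\emptyset$, so $\RHom(S,g^*F)=0$.
\end{proof}

\begin{proposition}\label{start}
Let $\cC$ be a proper pretriangulated dg category over $\Q$ with a full exceptional
collection. Then its homotopy category is realizable.
\end{proposition}
\begin{proof}
We show by induction on the length of the collection that $\cC$ is quasi-equivalent
to ${}^\perp T\subset D(P)$, where $T$ is an exceptional sequence of ideals which
contains $P$ itself. Corollary \ref{makestrong} then finishes the proof. For
$\cC=0$ take $P=\{0\}$.

Let $\cC=\langle J_0,\cC'\rangle$, with $J_0$ exceptional and $\cC'={}^\perp T$. A
dg category with such a decomposition is determined up to quasi-equivalence by
$\cC'$ and the dg module $\RHom(J_0,-)$ on $\cC'$, see \cite[\S4]{KL} or
\cite[\S3]{O}. Since $\cC'$ is admissible, this module is $\RHom(G,-)$ for some
$G\in{}^\perp T$. Since $P=\up0$ belongs to $T$, we have $G(0)=0$. Apply Lemma
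\ref{adjoin}, shifting $J_0$ along with $G$. We have $\RHom(J,g^*T)=\RHom(G,T)=0$.
So the exceptional sequence of ideals $(\ell_c\ (c\ne\emptyset),\,g^*T)$ has left
orthogonal $\langle J,g^*\cC'\rangle$, which is quasi-equivalent to $\cC$. The
sequence contains $g^*P=W$.
\end{proof}

\begin{proposition}\label{divide}
If $\cN$ is realizable and $G\in\cN$ is exceptional, then $\cN/\langle G\rangle$ is
realizable.
\end{proposition}
\begin{proof}
Let $\cN={}^\perp T\subset D(P)$ for a strong family $T$. Adding a greatest element
to $P$, and its principal ideal to $T$, does not change $D(P)/\langle T\rangle$.
So we may assume $P\in T$, and then $G(0)=0$. Apply Lemma \ref{adjoin}. As $G$ is
exceptional, the map
$$\Q=\RHom(J,J)\to\RHom(J,g^*G)=\RHom(G,G)$$
is an isomorphism. Hence $\RHom(J,S)=0$, and
\begin{equation}\label{sequence}
(\ \ell_c\ (c\ne\emptyset),\ g^*T,\ S,\ J\ )
\end{equation}
is an exceptional sequence. The quotient of $D(W)$ by it is $\cN/\langle G\rangle$.

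It remains to replace $J$ by ideals. Form $W'$ by adding to $W$ an element $r_c$
for each $c\subsetneq A$. Declare $r_b\le r_c$ if $b\subseteq c$, and $w<r_c$ if
$w\in\ell_c$. Put $\ell'_c=\dn r_c$ for $c\ne A$, and
$\ell'_A=\ell_A\cup\{r_c\mid c\subsetneq A\}$. The complex \eqref{koszul} embeds in
the Koszul complex of the ideals $\ell'_c$. The quotient vanishes on $W$. Its value
at $r_b$ is the Koszul complex indexed by $\{c\mid b\subseteq c\subseteq A\}$,
which is exact. So the embedding is a quasi-isomorphism.

For $b\ne A$ consider the restriction maps
$\RHom(\ell'_c,\ell'_b)\to\RHom(\ell_c,\ell_b)$. They are isomorphisms for
$c\ne A$. By the quasi-isomorphism, so is the map for $c=A$, whose target is zero.
Put $R=\{\ell'_c\mid c\ne A\}$. We have shown that $\ell'_A\in{}^\perp R$ and
$\langle J,R\rangle=\langle R,\ell'_A\rangle$. By \eqref{extend}, replacing $J$ in
\eqref{sequence} by $(R,\ell'_A)$ gives an exceptional sequence in $D(W')$ with the
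same quotient. Corollary \ref{makestrong} applies to it.
\end{proof}

\begin{theorem}\label{universal}
For $\cC$ as in Proposition \ref{start}, the quotient of $\cC$ by any exceptional
sequence is realizable. In particular, there is a realizable category $\cN\ne0$
with $K_0(\cN)=0$.
\end{theorem}
\begin{proof}
The first claim follows from Propositions \ref{start} and \ref{divide}. The blow-up
of $\mathbb P^2_\C$ in ten points has a full exceptional collection of $13$ line
bundles. For points in general position it also has an exceptional collection of
$13$ line bundles which is not full \cite[Theorem 1.1]{Kr}. The proof in \cite{Kr}
uses generality only for the vanishing of $h^0$ of finitely many divisor classes.
This is a nonempty Zariski open condition, so we may take the points in
$\mathbb P^2(\Q)$. Then both collections are defined and exceptional over $\Q$. The
first is full by the blow-up formula. The second is not, since otherwise it would
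generate the first over $\C$ as well. Let $\cN$ be the quotient by the second
collection.
\end{proof}

\section{From posets to the boundary of a simplex}\label{simplex}

Let $\partial_n$ be the poset of proper subsets of $[n]$. We call the ideals
$\dn([n]\setminus\{i\})$ its \emph{facets}. In this section we show that every
realizable category is realizable on $\partial_n$ for large $n$.

\medskip

{\bf Main idea.} The passage to $\partial_n$ is easy from a \emph{semilattice}, by
which we mean a poset where any two elements have a meet. The cube of Lemma
\ref{cube} is a semilattice, but we must divide by the boxes $F_j$, and the posets
of Lemma \ref{rotate} are not semilattices. So we build a semilattice in which a
long stretch of the sequence $(x_t)$ is represented by ideals, and we take a power
of it.

\begin{definition}
A \emph{clock of length} $m$ is a semilattice $L$ with ideals
$X_0\subsetneq\dots\subsetneq X_{m+1}=L$ and strong families $R_0,\dots,R_m$ such
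that:
\begin{enumerate}
\item[(C1)] for $0\le t\le m$, the sequence
$T_t=(R_0,\dots,R_t,X_t,X_{t+1},R_{t+1},\dots,R_m)$ is a full strong exceptional
collection;
\item[(C2)] for $1\le t\le m$, some $Y_t\in R_t$ satisfies $X_t\cap Y_t=X_{t-1}$
and $X_t\cup Y_t=X_{t+1}$.
\end{enumerate}
\end{definition}

Given a clock, put $R=\bigcup R_t$ and define $f\colon L\to\{0<1\}$ by
$f^{-1}(0)=X_m$. By (C1), $f^*$ is an equivalence onto ${}^\perp R$. Its right
adjoint $\pi$ is the quotient by $\langle R\rangle$. Condition (C2) gives exact
sequences
\begin{equation}\label{flip}
0\to X_{t-1}\to X_t\oplus Y_t\to X_{t+1}\to0 .
\end{equation}
Starting from the nonzero map $\pi X_m=x_0\to x_1=\pi X_{m+1}$, descending
induction gives
\begin{equation}\label{time}
\pi X_t=x_{t-m}.
\end{equation}

\begin{lemma}\label{clock}
There is a clock of length $m$ for every $m\ge0$ divisible by $3$.
\end{lemma}
\begin{proof}
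For $m=0$ take $L=\{0<1\}$ and $R_0=\emptyset$. Suppose that $L$ is a clock of
length $m$, with $3\mid m$. Let $Z=\{s,e,a,r\}$ be the semilattice with relations
$s<e<a$ and $s<r$. Denote its principal ideals by
$\mathsf s,\mathsf e,\mathsf a,\mathsf r$, and put
$\mathsf b=\mathsf e\cup\mathsf r$. The only nonzero $\Ext^{>0}$ between these five
ideals is $\Ext^1(\mathsf b,\mathsf s)$. We make $Z\times L$ a clock of length
$m+3$. Write $\mathsf zU$ for $\mathsf z\times U$.

For $t\le m+1$ put $X'_t=\mathsf eX_t$. For $t\le m$ let $R'_t$ consist of the
$\mathsf zU$ with $\mathsf z$ principal and $U\in R_t$, and add $\mathsf sX_0$ to
$R'_0$. Finally put
\begin{align*}
R'_{m+1}&=\{\mathsf rX_m,\ \mathsf rL,\ \mathsf aX_m\},&
X'_{m+2}&=\mathsf eL\cup\mathsf aX_m,\\
R'_{m+2}&=\{\mathsf bL\},& X'_{m+3}&=\mathsf bL\cup\mathsf aX_m,\\
R'_{m+3}&=\{\mathsf aL\},& X'_{m+4}&=Z\times L.
\end{align*}
Condition (C2) holds with $Y'_t=\mathsf eY_t$ for $t\le m$, followed by
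$\mathsf aX_m$, $\mathsf bL$, $\mathsf aL$. We check (C1) in four parts.

\smallskip

$(1)$ \emph{For $t\le m$ the family $T'_t$ is strong.} Suppose that
$\Ext^{>0}(\mathsf zU,\mathsf z'U')\ne0$ for two members. By the K\"unneth formula
there are two cases. In the first, $(\mathsf z,\mathsf z')=(\mathsf b,\mathsf s)$
and $\RHom(U,U')\ne0$. Then $U=L$ and $U'\in R\cup\{X_0\}$. But $L\in{}^\perp R$,
and $\RHom(L,X_0)=\RHom(x_1,x_0[-m/3])=0$ by \eqref{time}. In the second case,
$\mathsf z\subseteq\mathsf z'$ and $\Ext^{>0}(U,U')\ne0$. Then $U=X_i$ and $U'=X_j$
with $i\ge j+2$. So $j<m$, which forces $\mathsf z'\subseteq\mathsf e$. As $i>0$,
we get $\mathsf z=\mathsf z'=\mathsf e$ and $i,j\in\{t,t+1\}$, a contradiction.

\smallskip

$(2)$ \emph{For $t\le m$ the family $T'_t$ is full.} It generates
$\mathsf z\boxtimes D(L)$ for $\mathsf z=\mathsf e,\mathsf a,\mathsf r$. By the
exact sequence $0\to\mathsf s\to\mathsf e\oplus\mathsf r\to\mathsf b\to0$, it
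generates $\mathsf sL$. By \eqref{time}, $R\cup\{X_0,L\}$ generates $D(L)$. So
$T'_t$ also generates $\mathsf s\boxtimes D(L)$.

\smallskip

$(3)$ \emph{For $t=m+1,m+2,m+3$ the family $T'_t$ is full and strong.} No member of
$R$ contains $X_m$. So the members of $T'_{t-1}$ which strictly contain $X'_{t-1}$
are, in the three cases,
$$\mathsf eL,\ \mathsf aX_m,\ \mathsf bL,\ \mathsf aL;\qquad\quad
X'_{m+2},\ \mathsf bL,\ \mathsf aL;\qquad\quad X'_{m+3},\ \mathsf aL.$$
Each of them contains $X'_t$ or $Y'_t$. Thus
$\Hom(X'_t\oplus Y'_t,U)\to\Hom(X'_{t-1},U)$ is onto for every member
$U\ne X'_{t-1}$ of $T'_{t-1}$. The long exact sequences of \eqref{flip} show that
replacing $X'_{t-1}$ by $X'_{t+1}$ keeps the family full and strong.

\smallskip

$(4)$ \emph{No member of $T'_t$ is contained in an earlier one.} Call
$R'_0,\dots,R'_m$ and $X'_0,\dots,X'_{m+1}$ old, and the seven displayed ideals
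new. Among old members other than $\mathsf sX_0$, the claim follows from (C1) for
$L$ by projection. No member outside $R'_0$ is contained in $\mathsf sX_0$, because
no member of $R_1,\dots,R_m$ is contained in $X_0$. The projection of a new member
to $L$ contains $X_m$, and its projection to $Z$ is not contained in $\mathsf e$.
So it is contained in no old member. What remains is to compare the new members
with each other, and $\mathsf eL$ with $R'_{m+1}$. This is read off from the
displayed list.
\end{proof}

\begin{proposition}\label{semilattice}
Every realizable category is realizable on a semilattice.
\end{proposition}
\begin{proof}
Let $T$ be a strong family in $P$. We may assume $P\ne\{0\}$. In the notation of
Lemma \ref{cube},
$$D(P)/\langle T\rangle=D(2^V)/\langle F_1,\dots,F_k,\iota T\rangle.$$
After shifting the boxes we may assume that there is no $\Ext^{>0}$ between the
members of $\{F_1,\dots,F_k\}\cup\iota T$, and that $F_j=x_{t_j}$ with
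$t_1\le\dots\le t_k\le t_{k+1}=0$. Choose a clock $L$ of length $m$ such that all
$u_j=t_j+m\mathbf 1$ are nonnegative, and put $u_0=-\mathbf 1$. We work in the
semilattice $L^V$.

For $1\le j\le k+1$ and $v\in V$, write $u=u_{j,v}$ and put
$$\mathcal A_{j,v}=\{X_u,X_{u+1}\}\cup\bigcup_{t>u}R_t,\qquad
\mathcal B_{j,v}=\bigcup_{u_{j-1,v}<t\le u}R_t .$$
Let $\mathbf R_j$ be the set of products $\prod_vU_v$ with
$U_v\in\mathcal A_{j,v}\cup\mathcal B_{j,v}$ for all $v$ and
$U_v\in\mathcal B_{j,v}$ for at least one $v$. Let $\mathbf G_j$ be the set of
products with $U_v\in\{X_{u_{j,v}},X_{u_{j,v}+1}\}$ for all $v$. By (C1) and the
K\"unneth formula,
\begin{align*}
\Ext^{>0}(\mathbf R_i\cup\mathbf G_i,\ \mathbf R_j\cup\mathbf G_j)&=0
 &&\text{for }i\le j,\\
\RHom(\mathbf G_j,\mathbf R_i)&=0&&\text{for }i\le j,\\
\RHom(\mathbf R_j,\mathbf R_i)=\RHom(\mathbf R_j,\mathbf G_i)&=0&&\text{for }i<j.
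\end{align*}
Indeed, the first vanishing holds in every factor. When the target is in
$\mathbf R_i$, use a factor in which the target lies in $\mathcal B_{i,v}$. When
the target is in $\mathbf G_i$, use a factor in which the source lies in
$\mathcal B_{j,v}$. Put $\mathbf R=\bigcup_j\mathbf R_j$. It follows that
$\mathbf R\cup\mathbf G_j$ is strong for every $j$.

The family $\mathcal A_{1,v}\cup\mathcal B_{1,v}$ generates $D(L)$. For $j>1$, the
families $\mathcal A_{j,v}\cup\mathcal B_{j,v}$ and $\mathcal A_{j-1,v}$ generate
the same subcategory, namely the left orthogonal of the $R_t$ with
$t\le u_{j-1,v}$. By induction on $j$, the families
$\mathbf R_1,\dots,\mathbf R_j$ and the products of members of the
$\mathcal A_{j,v}$ generate $D(L^V)$. For $j=k+1$ this gives
$$D(L^V)=\langle\mathbf R,\mathbf G_{k+1}\rangle
=\langle\mathbf R,\ (f^V)^*D(2^V)\rangle .$$
So the quotient by $\langle\mathbf R\rangle$ is the right adjoint of $(f^V)^*$,
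which applies $\pi$ in every factor. By \eqref{time} it sends
$\prod_vX_{u_{j,v}}\in\mathbf G_j$ to $F_j$.

For $U\in T$, the quotient functor sends the ideal
$\widetilde U=(f^V)^{-1}(\iota U)$ to $\iota U$. This ideal has a finite left
resolution by sums of members of $\mathbf G_{k+1}$. Hence
$\RHom(\widetilde U,\mathbf R)=0$ and $\Ext^{>0}(\mathbf R,\widetilde U)=0$. By
Lemma \ref{reduction}, the family consisting of $\mathbf R$, the products
$\prod_vX_{u_{j,v}}$ for $1\le j\le k$, and the ideals $\widetilde U$ is strong. It
has the required quotient.
\end{proof}

The last step adapts the familiar argument that the Betti numbers of a monomial
ideal are supported on its lcm-lattice, compare \cite{GPW}.

\begin{theorem}\label{boundary}
Let $\cN$ be realizable. For all sufficiently large $n$ there is a strong family
$T$ in $\partial_n$ which contains all facets and satisfies
$D(\partial_n)/\langle T\rangle\simeq\cN$.
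\end{theorem}
\begin{proof}
By Proposition \ref{semilattice}, $\cN\simeq D(L)/\langle T_0\rangle$ for a strong
family $T_0$ in a semilattice $L$. Let $n\ge2|L|$, and choose
$\rho\colon[n]\to L$ with at least two elements in every fiber. Define monotone
maps $f\colon\partial_n\to L$ and $j\colon L\to\partial_n$ by
$$f(a)=\bigwedge_{i\notin a}\rho(i),\qquad j(p)=\{i\mid p\not\le\rho(i)\}.$$
Then $p\le f(a)$ if and only if $j(p)\subseteq a$. Also $fj=\mathrm{id}$,
$jf\le\mathrm{id}$ and $j(0)=\emptyset$. So $f^{-1}(U\setminus U')$ is homotopy
equivalent to $U\setminus U'$, and $f^*$ is fully faithful by Lemma \ref{ext}. Put
$$R=\{\dn([n]\setminus a)\mid a\in\partial_n\setminus j(L)\}.$$
No $j(p)$ is a singleton, so $R$ contains the facets. Its members are projective.
It suffices to show that $D(\partial_n)=\langle R,f^*D(L)\rangle$, for then we can
take $T=R\cup f^*T_0$.

Let $U$ be an ideal of $L$ and $a\notin j(L)$. The map $b\mapsto b\cap a$ retracts
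$f^{-1}(U)\setminus\dn([n]\setminus a)$ onto the poset of nonempty faces of the
simplicial complex $\{b\subseteq a\mid f(b)\in U\}$. Pick $i\in a\setminus jf(a)$.
Every $j(p)$ contained in $a$ is contained in $jf(a)$, so it does not contain $i$.
Hence $f(b\cup\{i\})=f(b)$ for all $b\subseteq a$, and the complex is a cone with
apex $i$. This proves $f^*D(L)\subseteq{}^\perp R$.

Suppose that $F\ne0$ is left orthogonal to both $R$ and $f^*D(L)$. Let $a$ be
minimal with $F(a)\not\simeq0$. Since $f^*(\up p)=\up j(p)$, we have
$a\notin j(L)$. The module $\dn([n]\setminus a)$ has a Koszul resolution by the
injectives $\up b$ with $b\subseteq a$. So $\RHom(F,\dn([n]\setminus a))$ is a
shift of $F(a)^*$ and is nonzero, a contradiction.
\end{proof}

\section{The case of the permutohedral fan}\label{toric}

Let $\Sigma$ be the permutohedral fan, so that $\cS$ is the set of nonempty proper
subsets of $[n]$. We write $x(S)=\sum_{i\in S}x_i$ for $x\in\mathbb R^n$. Then
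$M=\{m\in\Z^n\mid m([n])=0\}$. Fix integers $k\ge1$ and $n_S\ge k$, and put
$v_S=n_Se_S$.

\medskip

{\bf Main idea.} We first construct a strong exceptional collection of line bundles
of maximal length on $\PS$ (Proposition \ref{roots}). For $k=n_S=1$ it is, up to
the usual dualities, the collection of Schubert matroid polytopes of Sanchez
\cite{S}. The idea of retracting a difference of such polytopes to a greedy vertex
also comes from \cite{S}. The collection contains a copy of the projectives of
$\partial_n$, and all ideals of $\partial_n$ correspond to line bundles (Lemma
\ref{psi}). We then replace the projectives by the family of Theorem
\ref{boundary}.

\medskip

{\bf Details of proof.} Consider disjoint subsets $B_1,\dots,B_l$ of $[n]$ with
$l\ge0$, integers $0<r_j<|B_j|$, and a point $z\in\Z^n$ with $z([n])+\sum r_j=1$.
Put $C_j=B_1\cup\dots\cup B_j$, $C_0=\emptyset$, $B=C_l$ and $\Box=z+[0,1]^B$. The
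associated \emph{nested polytope} is
$$Q=\{x\in\Box\mid x([n])=1,\ \ (x-z)(C_j)\le r_1+\dots+r_j\text{ for all }j\}.$$
Its \emph{center} $y=z+\sum_j(r_j/|B_j|)e_{B_j}$ lies in the relative interior of
$\Box$ and turns all the displayed inequalities into equalities. Put
$h_Q(S)=\max_{x\in Q}x(S)$. We call $S$ \emph{tight} for $Q$ if $y(S)=h_Q(S)$.

\begin{lemma}\label{nested}
Let $Q$ be a nested polytope.
\begin{enumerate}
\item Every face $G$ of $Q$ is a lattice polytope whose normal fan is refined by
$\Sigma$. Thus for any chain of subsets, some vertex of $G$ maximizes $x(S)$ on $G$
for all $S$ in the chain.
\item $S$ is tight for $Q$ if and only if $S\cap B\in\{C_0,\dots,C_l\}$.
\item For a chain $\tau\subseteq\cS$, the number of translation classes of nested
polytopes for which all $S\in\tau$ are tight equals the number $\mu(\tau)$ of
maximal chains containing $\tau$.
\end{enumerate}
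\end{lemma}
\begin{proof}
$(1)$ The affine hull of a face is given by fixing, at integer values, some
coordinates and the sums over the blocks of a partition of the other coordinates.
So the vertices are integral and the edges are parallel to vectors $e_i-e_j$. The
latter implies that $\Sigma$ refines the normal fan.

$(2)$ By linear programming duality, $S$ is tight if and only if
$e_{S\cap B}\in\mathbb Re_B+\sum_j\mathbb R_{\ge0}e_{C_j}$. For a vector in this
cone, viewed as a function on $B$, every superlevel set is one of the $C_j$.

$(3)$ The polytope determines its data. Indeed, $\Box$ is the smallest face of the
tiling by unit cubes which contains $Q$, and the inequalities with $0<j<l$ define
the facets of $Q$ that meet the relative interior of $\Box$. So translation classes
correspond to sequences $(B_j,r_j)_j$. Let $c_u$ be the number of such sequences in
a set with $u$ elements. Then
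$$\sum_{u\ge0}c_u\frac{\xi^u}{u!}
=\frac{e^\xi}{1-\sum_{b\ge1}(b-1)\xi^b/b!}=\frac1{1-\xi},$$
so $c_u=u!$. The chain $\tau$ defines an ordered partition of $[n]$, say with
blocks of sizes $u_1,u_2,\dots$. By $(2)$, all $S\in\tau$ are tight if and only if
every $B_j$ lies in one block and these blocks occur in weakly increasing order.
So the number of classes is $\prod u_i!=\mu(\tau)$.
\end{proof}

\begin{lemma}\label{difference}
Let $Q\not\subseteq Q'$ be nested polytopes. Let $\tau$ be a possibly empty chain
of sets which are tight for $Q$ and satisfy $h_Q(S)=h_{Q'}(S)$. Let $G$ be the face
of $Q$ on which $x(S)=h_Q(S)$ for all $S\in\tau$. Then $G\setminus Q'$ is nonempty
and contractible.
\end{lemma}
\begin{proof}
We mark the data of $Q'$ with primes. Note that $y\in G$. If
$\Box\not\subseteq\Box'$, then the relative interior of $\Box$ misses $\Box'$, and
$G\setminus Q'$ is star-shaped about $y$.

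Let $\Box\subseteq\Box'$. A point of $Q$ lies outside $Q'$ if and only if it
violates one of the upper bounds on the sums $x(C'_j)$. So if $G\setminus Q'$ is
nonempty, it is star-shaped about a vertex of $G$ which maximizes all these sums.

Suppose that $G\subseteq Q'$. For $S\in\tau$, the point $y$ then maximizes $x(S)$
on $Q'\cap\Box$. As $y$ is in the relative interior of $\Box$, the argument of
Lemma \ref{nested}(2) shows that $S\cap B=C'_j\cap B$ for some $j$. So
$x(S)-x(C'_j)$ is constant on $\Box$. Therefore a vertex of $Q$ which maximizes all
$x(C'_j)$ on $Q$ lies in $G$, and hence in $Q'$. Then all the upper bounds hold on
$Q$, which contradicts $Q\not\subseteq Q'$.
\end{proof}

Define strictly increasing maps $\phi_S\colon\Z\to\Z$ by $\phi_S(kq+r)=n_Sq+r$ for
$0\le r<k$. Let $\cH\subset\Z^{\cS}$ be the set of functions
$$h(S)=\phi_S(h_Q(S))+\epsilon(S),\qquad
0\le\epsilon(S)<\phi_S(h_Q(S)+1)-\phi_S(h_Q(S)),$$
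where $Q$ is a nested polytope and the support of $\epsilon$ is a chain of sets
which are tight for $Q$. The function $h$ determines $Q$ and $\epsilon$. Replacing
$h$ by $h+m$, for $m\in M$, corresponds to translating $Q$ by $km$. So $\cH$ is
$M$-invariant.

\begin{proposition}\label{roots}
The line bundles $\cL(h)$, $h\in\cH/M$, form a strong exceptional collection of
maximal length on $\PS$.
\end{proposition}
\begin{proof}
We use the following result \cite[Theorem III.6]{ABKW}, see also \cite{AP}. Suppose
that a smooth projective fan refines the normal fans of lattice polytopes $G$ and
$G'$. Then $G\setminus G'$ has the same reduced cohomology as the subcomplex
spanned by the rays on which the support function of $G$ exceeds that of $G'$.

Let $h,h'\in\cH$ come from $(Q,\epsilon)$ and $(Q',\epsilon')$. Then
$\{h>h'\}=I\sqcup\tau_0$, where
$$I=\{h_Q>h_{Q'}\},\qquad \tau_0=\{h_Q=h_{Q'},\ \epsilon>\epsilon'\}.$$
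The set $\tau_0$ is a chain of sets which are tight for $Q$. If $Q\subseteq Q'$,
then $I=\emptyset$, and $\{h>h'\}$ is empty or a simplex. Suppose
$Q\not\subseteq Q'$. Filter the augmented chain complex of $I\cup\tau_0$ by the
intersection $\tau$ of a simplex with $\tau_0$. The graded pieces are shifts of the
augmented chain complexes of $I\cap\mathrm{link}(\tau)$. Apply the quoted result to
the fan of the toric stratum of $\tau$, and to the faces $G\subseteq Q$ and
$G'\subseteq Q'$ on which all $x(S)$, $S\in\tau$, are maximal. These faces lie in
the same translate of $\tau^\perp$, and $G\setminus G'=G\setminus Q'$. By Lemma
\ref{difference}, every graded piece is acyclic. By Proposition \ref{standard}, the
collection is strong.

Now we count. The value $\epsilon(S)$ can be positive only if $h_Q(S)\equiv-1$
modulo $k$, and then it has $n_S-k$ possible positive values. For a chain $\tau$,
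the map $M\to\Z^\tau$, $m\mapsto(m(S))_{S\in\tau}$, is onto. So a translation class
of nested polytopes contains $k^{n-1-|\tau|}$ classes modulo $kM$ with
$h_Q\equiv-1$ on $\tau$. By Lemma \ref{nested}(3),
$$|\cH/M|=\sum_\tau\mu(\tau)\,k^{n-1-|\tau|}\prod_{S\in\tau}(n_S-k)
=\sum_{\sigma\text{ maximal}}\ \prod_{S\in\sigma}n_S=\operatorname{rk}K_0(\PS).
\qedhere$$
\end{proof}

From now on the $n_S$ are as in Theorem \ref{main}, with $k=3$ in case (a) and
$k=1$ in case (b). In case (a), $n_S$ is a positive multiple of $3$, because
$|S|(n-|S|)$ divides $n!$. In both cases $\phi_S(0)=0$ and $\phi_S(1)=1$.

For an ideal $U$ of $\partial_n$, define $w_U\in\Z^{\cS}$ by $w_U(S)=0$ if $S\in U$
and $w_U(S)=1$ otherwise. Then $w_{\dn a}=h_Q$ for the nested polytope
$Q=\mathrm{conv}(e_i\mid i\notin a)$. So the set
$\Pi=\{w_{\dn a}\mid a\in\partial_n\}$ is contained in $\cH$. Sending $\dn a$ to
$\cL(w_{\dn a})$, and inclusions to inclusions, defines an exact functor $\Psi$
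from $D(\partial_n)$ to the equivariant derived category of $\PS$.

\begin{lemma}\label{psi}
Let $F,F'\in D(\partial_n)$, and let $U,U'$ be ideals of $\partial_n$.
\begin{enumerate}
\item $\Ext^i_\T(\Psi F,\Psi F')=\Ext^i(F,F')\otimes_\Q\C$.
\item $\Psi$ turns a projective resolution of $U$ into a left resolution of
$\cL(w_U)$.
\item $\RHom_\T(\Psi F,\cL(h))=0$ for all $h\in\cH\setminus\Pi$.
\item If $w_U=w_{U'}+m$ with $0\ne m\in M$, then $U$ and $U'$ are facets.
\end{enumerate}
\end{lemma}
\begin{proof}
$(1)$ It suffices to check this for projectives. There it follows from Proposition
\ref{roots}, since $w_{\dn a}\ge w_{\dn b}$ if and only if $a\subseteq b$.

$(2)$ Consider the chart of $\mathcal U$ on which the coordinates outside a chain
$\sigma$ are invertible, and a weight $c\in\Z^{\cS}$. The sections of $\cL(w_U)$ of
weight $c$ on this chart form a line if $c\ge w_U$ on $\sigma$, and vanish
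otherwise. If $c$ takes a negative value on $\sigma$, they vanish for every $U$.
Otherwise let $a$ be the largest $S\in\sigma$ with $c(S)=0$, and let $a=\emptyset$
if there is none. Then this weight space is the complexified value at $a$ of the
module $U$, naturally in $U$. Evaluation at $a$ is exact, which proves the claim.

$(3)$ We may assume $F=\dn a$. By Proposition \ref{roots}, it suffices to show that
$h\in\cH$ and $h\le w_{\dn a}$ imply $h\in\Pi$. The nested polytope $Q$ of such an
$h$ is a lattice polytope contained in $\mathrm{conv}(e_i\mid i\notin a)$, so it is
a face of this simplex. Then $h_Q$ takes only the values $0$ and $1$. In both cases
(a) and (b) this forces $\epsilon=0$.

$(4)$ Choose $i$ with $m_i>0$. Then $w_U(\{i\})>0$ and $w_U([n]\setminus\{i\})<1$.
So $U=\dn([n]\setminus\{i\})$. The claim for $U'$ follows by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
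The convex hull of the permutations of the vector $(n-1,n-3,\dots,1-n)$ has normal
fan $\Sigma$. It is cut out in $M_{\mathbb R}$ by the inequalities
$x(S)\le|S|(n-|S|)$. Its polar has face fan $\Sigma$ and vertices
$e_S/(|S|(n-|S|))$. So $\PS$ is Fano in case (a).

By Theorems \ref{universal} and \ref{boundary}, for large $n$ there is a strong
family $T$ in $\partial_n$ which contains the facets and satisfies
${}^\perp T\ne0$ and $K_0({}^\perp T)=0$. The last condition gives
$|T|=|\partial_n|=|\Pi|$. Choose $0\ne F\in{}^\perp T$. Put
$$\Pi'=\{w_U\mid U\in T\},\qquad \cH'=(\cH\setminus(\Pi+M))\cup(\Pi'+M).$$
We claim that the line bundles $\cL(h)$, $h\in\cH'/M$, form the required
collection.

\smallskip

{\bf Step 1.} \emph{The length is maximal.} The sets $\Pi$ and $\Pi'$ have the same
size, and both contain the functions of the facets. By Lemma \ref{psi}(4), they
meet the same number of $M$-orbits. By Lemma \ref{psi}(2) and (3), $\Pi'$ is
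disjoint from $\cH\setminus\Pi$. Hence $|\cH'/M|=|\cH/M|$.

\smallskip

{\bf Step 2.} \emph{For all $U\in T$ and $h\in\cH'$ we have}
\begin{equation}\label{vanish}
\Ext^{>0}_\T(\cL(w_U),\cL(h))=0\qquad\text{and}\qquad\RHom_\T(\Psi F,\cL(h))=0.
\end{equation}
For $h\in\Pi'$ this follows from Lemma \ref{psi}(1), and for $h\in\cH\setminus\Pi$
from Lemma \ref{psi}(3). Let $0\ne m\in M$. By Lemma \ref{psi}(4), an element of
$\Pi+m$ either lies in $\cH\setminus\Pi$ or is the function of a facet, and in the
latter case it lies in $\Pi'$. So \eqref{vanish} holds for $h\in\Pi+m$. By Lemma
\ref{psi}(2), the line bundle of an element of $\Pi'+m$ has a finite left
resolution by sums of line bundles from $\Pi+m$. So \eqref{vanish} holds for
$h\in\Pi'+m$ too.

\smallskip

{\bf Step 3.} \emph{The collection is strong and not full.} By Proposition
\ref{roots} and the same resolutions, $\Ext^{>0}_\T(\cL(h),\cL(h'))=0$ for all
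$h\in\cH$ and $h'\in\cH'$. Together with \eqref{vanish}, the $M$-invariance of
$\cH'$ and Proposition \ref{standard}, this shows that the collection is strong.
The complex $\Psi F$ is nonzero by Lemma \ref{psi}(1). By \eqref{vanish} and
Proposition \ref{standard}, it is left orthogonal to the collection in
$\mathbf D^b(coh(\PS))$. So the collection is not full.

\smallskip

Finally, $\PS$ has a full exceptional collection \cite{Ka}, necessarily of the same
length as ours. Both $K_0$ and Hochschild homology are additive in semiorthogonal
decompositions, so they vanish for the orthogonal of our collection.
\end{proof}

\section{Comments}\label{comments}

By \cite{BW}, a counterexample to Conjecture \ref{conj} has Picard rank at least
three. Ours have dimension $n-1$ and Picard rank $2^n-n-1$. The construction passes
to a power set many times, so the resulting $n$ is very large, and we have not
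tried to estimate it. It would be interesting to know the smallest dimension and
the smallest Picard rank in which the conjecture fails.

\smallskip

The Fano examples of Theorem \ref{main} have nontrivial stabilizers along the toric
divisors, and the permutohedral varieties are not Fano for $n\ge4$. We do not know
whether the statement of Conjecture \ref{conj} holds for smooth toric Fano
\emph{varieties}.

\smallskip

Krah's surface is used only in Theorem \ref{universal}. Any non-full exceptional
sequence of maximal length, in a proper dg category over $\Q$ with a full
exceptional collection, would serve equally well. A direct combinatorial
construction of a non-full strong family of $2^n-1$ ideals in $\partial_n$ could
lead to much smaller examples.

\begin{thebibliography}{99}

\bibitem{AA} K. Altmann, M. Altmann,
{\em Exceptional sequences of $8$ line bundles on $(\mathbb P^1)^3$}.
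arXiv:2108.11806.

\bibitem{ABKW} K. Altmann, J. Buczy\'nski, L. Kastner, A.-L. Winz,
{\em Immaculate line bundles on toric varieties}. arXiv:1808.09312.

\bibitem{AP} K. Altmann, D. Ploog,
{\em Displaying the cohomology of toric line bundles}. arXiv:1903.08009.

\bibitem{AW} K. Altmann, F. Witt,
{\em The structure of exceptional sequences on toric varieties of Picard rank two}.
arXiv:2112.14637.

\bibitem{BGKS} Ch. B\"ohning, H.-Ch. Graf von Bothmer, L. Katzarkov, P. Sosna,
{\em Determinantal Barlow surfaces and phantom categories}.
J. Eur. Math. Soc. 17 (2015), 1569--1592.

\bibitem{BCS} L. Borisov, L. Chen, G. Smith,
{\em The orbifold Chow ring of toric Deligne-Mumford stacks}.
J. Amer. Math. Soc. 18 (2005), 193--215.

\bibitem{BHo} L. Borisov, R. P. Horja,
{\em On the $K$-theory of smooth toric DM stacks}.
Contemp. Math. 401 (2006), 21--42.

\bibitem{BH} L. Borisov, Z. Hua,
{\em On the conjecture of King for smooth toric Deligne-Mumford stacks}.
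Adv. Math. 221 (2009), 277--301.

\bibitem{BW} L. Borisov, C. Wang,
{\em On strong exceptional collections of line bundles of maximal length on Fano
toric Deligne-Mumford stacks}. arXiv:1907.01135.

\bibitem{CT} W. Chang, Q. Tang,
{\em Tilting completion and full-rank self-orthogonal modules}. arXiv:2608.20722.

\bibitem{E} A. Efimov,
{\em Maximal lengths of exceptional collections of line bundles}.
J. London Math. Soc. 90 (2014), 350--372.

\bibitem{GPW} V. Gasharov, I. Peeva, V. Welker,
{\em The lcm-lattice in monomial resolutions}.
Math. Res. Lett. 6 (1999), 521--532.

\bibitem{GO} S. Gorchinskiy, D. Orlov,
{\em Geometric phantom categories}.
Publ. Math. IH\'ES 117 (2013), 329--349.

\bibitem{IY} O. Iyama, D. Yang,
{\em Silting reduction and Calabi-Yau reduction of triangulated categories}.
Trans. Amer. Math. Soc. 370 (2018), 7861--7898.

\bibitem{Ka} Y. Kawamata,
{\em Derived categories of toric varieties}.
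Michigan Math. J. 54 (2006), 517--535.

\bibitem{Kr} J. Krah,
{\em A phantom on a rational surface}.
Invent. Math. 235 (2024), 1009--1018; arXiv:2304.01269.

\bibitem{KL} A. Kuznetsov, V. Lunts,
{\em Categorical resolutions of irrational singularities}.
Int. Math. Res. Not. 2015, no. 13, 4536--4625.

\bibitem{O} D. Orlov,
{\em Smooth and proper noncommutative schemes and gluing of DG categories}.
Adv. Math. 302 (2016), 59--105.

\bibitem{S} M. Sanchez,
{\em Derived categories of permutahedral and stellahedral varieties}.
arXiv:2311.04203.

\bibitem{Se} J.-P. Serre,
{\em Groupes d'homotopie et classes de groupes ab\'eliens}.
Ann. of Math. 58 (1953), 258--294.

\end{thebibliography}
\end{document}
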